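# Free Minimal Flows of Lie Groups on Simply Connected Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-compact linear Lie group, connected or not and amenable or not, acts freely, minimally and ergodically by volume-preserving homeomorphisms on a closed simply connected manifold. The manifold can be chosen $j$-connected for any given $j$, or with any finitely presented fundamental group. We also construct free minimal flows on closed simply connected manifolds for all non-compact simply connected Lie groups and all non-compact connected semisimple Lie groups. In particular, the restrictions that Gromov and Zimmer found on the fundamental group of a manifold with a volume-preserving action of a simple Lie group fail for continuous actions.

## 1. Introduction

### 1.1. Minimal flows and the fundamental group

A *flow* $\mathcal F\colon\Gamma\curvearrowright M$ is a continuous action of a topological group. It is *minimal* if every orbit is dense, and *free* if every isotropy group is trivial. Dirbák [D1] singles out the following as a central problem of topological dynamics.

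> $(\mathcal P)$ *For a given locally compact group $\Gamma$, which compact spaces carry a free minimal $\Gamma$-flow?*

The oldest candidate for an obstruction is the fundamental group. Gottschalk asked whether a compact manifold that is minimal under $\mathbb R$ must have non-trivial fundamental group; see [CG]. One-dimensional invariants also drive the main results of [D1]. These determine the first cohomology of minimal flows of connected Lie groups under hypotheses that force a non-trivial first cohomotopy group. An aim stated there is to find methods that work without amenability.

### 1.2. Earlier constructions

The following sources of minimal flows are known to us.

- Fathi and Herman [FH], using the conjugation method of Anosov and Katok [AK], obtain a minimal $\mathbb R$-flow from a locally free action of $\mathbb T^2$. This answers Gottschalk's question negatively, for instance on $S^3\times S^3$.
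- A dense subgroup of a compact Lie group acts on that group freely and minimally. This covers only groups with a faithful finite-dimensional unitary representation.
- Homogeneous flows on quotients by lattices are often free and minimal, but their phase spaces have infinite fundamental group.
- Minimal flows of semisimple groups can be induced from parabolic subgroups [Stu]. This needs a minimal flow of the parabolic subgroup as input.
- Minimal skew products were constructed by Glasner and Weiss [GW], by Dirbák [D2] for amenable groups, and by Suzuki [Su] for amenable actions. They need a minimal base. With connected fibres, the fundamental group of the total space surjects onto that of the base.

We know of no earlier free minimal flow on a closed simply connected manifold for the affine group of the line, the Heisenberg group or $\mathrm{SL}_2(\mathbb R)$.

### 1.3. Simple groups and invariant volume

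For simple groups there is a strong reason to expect an obstruction. Suppose a connected non-compact simple Lie group with finite centre acts analytically and non-trivially on a closed manifold $M$, preserving a volume and an analytic connection. Gromov [Gr] proved that $\pi_1(M)$ then has a linear representation whose Zariski closure locally contains the acting group; see also Zimmer [Z]. In particular, $M$ is not simply connected. How much of this survives without the geometric structure is one of the questions of the Zimmer program [Fi].

### 1.4. The main aims of this paper

**(1)** *Decide whether a free minimal flow of a Lie group restricts the low-dimensional homotopy of its phase space, with or without an invariant volume.*

For linear groups it does not. By Theorem 6.1, for all $n$ and $j$ there is a closed $j$-connected manifold $M$ with the following property. Every non-compact Lie group that embeds in $\mathrm{SL}_n(\mathbb R)$ has a free, minimal, volume-preserving and ergodic flow on $M\times N$, for every closed connected smooth manifold $N$.

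**(2)** *Treat the simply connected and the semisimple groups that are not linear.*

By Theorem 6.2, each of them has a free minimal flow on a closed simply connected manifold.

**(3)** *Find a way of producing minimal flows that needs neither amenability nor a minimal base.*

This is Theorem 3.3.

Our flows are continuous, as in [D1]. We make no claim about smooth flows, and we do not determine all the spaces in $(\mathcal P)$.

The proofs combine four ideas.

- (i) A free flow has long towers that meet every orbit. We adapt the marker lemmas of Lindenstrauss [Li], Gutman [Gu] and Szabó [Sz].
- (ii) Over a long tower, any compact part of a *cone* can be moved into any open subset of it by a homeomorphism that almost commutes with the flow. The action on the link of the cone is irrelevant. This lets us run a category argument in the manner of [FH] and [GW].
- (iii) A flow of a triangular group can be switched off gradually by deforming the identity homomorphism, as in [Hi]. Together with induction and a blow-up (compare [KL]), this places free flows inside spheres.
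- (iv) A manifold version of Milnor's join [Mi] raises the connectivity, keeps an invariant measure, and is covered by bundles of cones.

## 2. Preliminaries

### 2.1. Conventions

Lie groups are second countable and may be disconnected, so countable discrete groups are included. An *embedding* of Lie groups is an injective continuous homomorphism; its image need not be closed. Manifolds are topological unless called smooth.

For a set $U$, we write $\Gamma U$ for the union of the orbits meeting $U$. Products carry the diagonal action. Auxiliary factors $\mathbb R^m$, $D^m$ (the closed unit disc) and $S^m$ carry the trivial action.

Let $Y$ be a closed manifold with an action. A *tube* around $Y$ in a space $Z$ is an equivariant embedding $Y\times D^m\to Z$ under which $Y\times\operatorname{int}D^m$ is open.

### 2.2. Quoted results

- **(R1)** Every Lie group has a compatible right-invariant metric whose closed balls are compact [Str].
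- **(R2)** On a closed connected smooth manifold, any two non-atomic Borel probability measures of full support are carried to each other by a homeomorphism [OU], [Fa].
- **(R3)** If $M$ is closed, $\dim M\ge5$ and $M\times\mathbb R^m$ is smoothable, then $M$ is smoothable [KS].
- **(R4)** A closed smooth manifold with a smooth action of a compact Lie group embeds equivariantly in an orthogonal representation [Mos].
- **(R5)** For every $N\ge2$ there is a central division algebra of degree $N$ over $\mathbb Q$ that splits over $\mathbb R$. The units of reduced norm one in an order form a cocompact lattice in $\mathrm{SL}_N(\mathbb R)$ [Mo, §6.8].
- **(R6)** Simply connected solvable Lie groups are linear. A connected Lie group is linear if its radical and a Levi factor are linear [Ho, Ch. XVIII].

### 2.3. Conical charts

An *open cone* is a space $\mathbb R^d$ with an action that preserves the norm and commutes with multiplication by non-negative scalars. Equivalently, it is the cone over an arbitrary flow on $S^{d-1}$. The action need not be linear.

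**Definition 2.1.** Let $\Gamma$ act on a closed manifold $M$. A *conical chart* is an invariant open set $E\subseteq M$ together with

- an equivariant map $\pi\colon E\to B$ onto a closed smooth manifold on which $\Gamma$ acts smoothly and freely,
- an invariant function $\|\cdot\|\colon E\to[0,\infty)$,
- a multiplication $[0,\infty)\times E\to E$ commuting with $\Gamma$.

We require local trivializations $\pi^{-1}(B')\cong B'\times\mathbb R^d$ in which these become the projection, the Euclidean norm and scalar multiplication.

We write $E_x=\pi^{-1}(x)$, $E(R)=\{\|z\|<R\}$ and $E[R]=\{\|z\|\le R\}$. The last set is compact. The product of a conical chart and an open cone is again a conical chart over the same base.

**Definition 2.2.** Two charts $E\to B$ and $E'\to B'$ are *adjacent* if $E\cap E'$ projects onto both bases. They *cross* if $(\pi,\pi')$ maps some compact subset of $E\cap E'$ onto $B\times B'$.

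A *linked atlas* is a finite cover of $M$ by conical charts with fibres of positive dimension, such that the adjacency graph is connected and some two charts cross.

A flow covered by conical charts is free. A linked atlas for $\Gamma$ is also one for every Lie group embedded in $\Gamma$.

## 3. Fundamental Tools

Throughout this chapter $\Gamma$ is a non-compact Lie group.

### 3.1. Towers

We first show that a smooth free flow has towers of any height whose base meets every orbit.

**Lemma 3.1.** *Let $\Gamma$ act smoothly and freely on a closed manifold $B$. Let $\Omega$ be a relatively compact open neighbourhood of $1$ in $\Gamma$, and let $\mathcal U$ be an open cover of $B$. Then there is a finite disjoint union $A$ of submanifolds, each contained in a member of $\mathcal U$, such that*

- *(a) the map $\Omega\times A\to B$, $(\gamma,v)\mapsto\gamma v$, is an open embedding;*
- *(b) some compact set $A_0\subseteq A$ meets every orbit.*

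*If only (a) is required, $A$ can be a disc through any prescribed point.*

*Proof.* Put $e=\dim B-\dim\Gamma$. Then $e\ge1$, since otherwise the orbits would be open and closed and $\Gamma$ would be compact. Put $L=\overline\Omega^{-1}\overline\Omega$.

*1st step.* Through every point there is an embedded copy $T$ of $\mathbb R^e$, centred at that point, which is transverse to the orbits, lies in a member of $\mathcal U$, and satisfies
$$\gamma\in L,\quad v\in T,\quad \gamma v\in T\quad\Longrightarrow\quad\gamma=1 .$$
For $\gamma$ near $1$ this follows from the inverse function theorem. For the remaining $\gamma\in L$ it follows from freeness and compactness, once $T$ is small. This proves the last assertion.

*2nd step.* We find a bounded open neighbourhood $O$ of $0$ in $T$ whose frontier $\partial O$ meets each orbit in at most $e$ points.

Consider the tuples $(v,\gamma_1,\dots,\gamma_e)$ such that $v$ and all $\gamma_iv$ lie in $T$ and the elements $1,\gamma_1,\dots,\gamma_e$ are distinct. By transversality they form a second countable manifold $\mathcal N$ of dimension $e$. By freeness, the points $v,\gamma_1v,\dots,\gamma_ev$ are distinct.

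Let $\Pi$ be the space of polynomials of degree at most $e+1$ on $\mathbb R^e$. Evaluation at these $e+1$ points is a submersion $\mathcal N\times\Pi\to\mathbb R^{e+1}$, because $\Pi$ interpolates arbitrary values. Its zero set has dimension $\dim\Pi-1$. Hence almost every $p\in\Pi$ vanishes at no more than $e$ points of any orbit. Take such a $p$ close to $|v|^2-2$ and put $O=\{|v|<2,\ p(v)<0\}$.

*3rd step.* Fix a compact neighbourhood $L_0$ of $1$. Choose finitely many such sets $O_i\subseteq T_i$, $i=1,\dots,r$, with $B=\bigcup_iL_0O_i$. Define successively
$$A_i=O_i\setminus L\big(\overline{A_1}\cup\dots\cup\overline{A_{i-1}}\big),\qquad A=\bigsqcup_iA_i .$$
Each $A_i$ is open in $T_i$. The map in (a) is a local diffeomorphism, and it is injective by construction. This proves (a).

Put $F=\bigcup_i\partial O_i$. A point of $\overline{O_i}$ lies in $F$, or in $A_i$, or in $L\overline{O_l}$ for some $l<i$. By induction, $\overline{O_i}\subseteq L^{i-1}(A\cup F)$. Therefore $B=L_0L^{r-1}(A\cup F)$.

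An orbit missing $A$ would thus consist of the $L_0L^{r-1}$-translates of finitely many points. By freeness, $\Gamma$ would be compact. So $\Gamma A=B$. The sets $\Gamma A'$, with $A'$ open and relatively compact in $A$, form an open cover of $B$. Compactness now gives (b). ∎

### 3.2. Almost commuting homeomorphisms

Let $\mathcal F\colon\Gamma\curvearrowright M$ be a flow on a closed manifold with a metric $d$. For a compact set $C\subseteq\Gamma$ and a homeomorphism $h$ of $M$, put
$$\delta_C(h)=\sup\{d(h\gamma z,\gamma hz):\gamma\in C,\ z\in M\}.$$
This is the uniform distance on $C\times M$ between $\mathcal F$ and $h\mathcal Fh^{-1}$. The next lemma produces homeomorphisms with small $\delta_C$ that move points a long way.

**Lemma 3.2.** *Let $E\to B$ be a conical chart with fibres of positive dimension. Let $U\subseteq M$ be open, let $C\subseteq\Gamma$ be compact, and let $R,\varepsilon>0$.*

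- *(a) If $x\in\pi(U\cap E)$, there is $h$ with $\delta_C(h)<\varepsilon$ and $h(E_x\cap E[R])\subseteq U$.*
- *(b) If $\pi(U\cap E)=B$, there is $h$ with $\delta_C(h)<\varepsilon$ such that $E[R]\subseteq\Gamma h^{-1}(U)$ and every orbit in $M$ contains a fixed point of $h$.*

*Proof.* We prove (b), and indicate (a) at the end. We may assume that $C$ is symmetric and contains $1$.

Choose a finite open cover $\mathcal U$ of $B$ such that each $B'\in\mathcal U$ has a trivialization and a non-empty open set $V'\subseteq\mathbb R^d$ with $B'\times V'\subseteq U$. Pick a non-zero point $y'\in V'$ for each $B'$. Fix $R'$ larger than $R$ and all the $|y'|$.

*1st step. An invariant notion of closeness.* Call two points of one fibre of $E[R']$ *$\eta$-close* if either

- both have norm at most $\eta$, or
- they lie on a common ray and their norms differ by at most $\eta$.

This relation is $\Gamma$-invariant. Multiplication is uniformly continuous on $[0,R']\times\{\|z\|=1\}$, and $0\cdot z$ depends only on $\pi(z)$. So we can fix $\eta\in(0,R)$ such that $\eta$-close points are at distance less than $\varepsilon/3$.

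*2nd step. An isotopy of the fibre.* For each $B'$ we define an isotopy $g_s$, $s\in[0,1]$, of $\mathbb R^d$. It starts at the identity, is supported in the ball of radius $R'$, and carries the closed ball of radius $R$ into $V'$.

Let $f$ be a radial homeomorphism, supported in the ball of radius $R'$, that sends $\eta y'/(2|y'|)$ to $y'$. The isotopy has three consecutive phases of equal length.

1. A radial isotopy shrinks the closed $R$-ball into the closed $\eta/2$-ball.
2. An isotopy supported in the $\eta$-ball moves the closed $\eta/2$-ball into $f^{-1}(V')$.
3. A radial isotopy from the identity to $f$ is applied.

By uniform continuity there is $\theta\in(0,1/3)$, common to all $B'$, with the following property. If $s,s'$ belong to one phase and $|s-s'|\le\theta$, then $g_s(y)$ and $g_{s'}(y)$ are equal or $\eta$-close, for every $y$.

*3rd step. Definition of $h$.* Let $\operatorname{dist}$ be the metric from (R1), and let $c=1+\max_{\kappa\in C}\operatorname{dist}(\kappa,1)$. Put
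$$\psi(\gamma)=\max\{0,\ 1-\theta\operatorname{dist}(\gamma,1)/c\}.$$
Then $\psi(1)=1$, the support $L_\psi$ of $\psi$ is compact, and $|\psi(\kappa\gamma)-\psi(\gamma)|\le\theta$ for all $\kappa\in C$ and $\gamma\in\Gamma$.

Choose a relatively compact open set $\Omega$ containing $CL_\psi$ and a point outside $L_\psi$. Take $A\supseteq A_0$ from Lemma 3.1. Choose a compactly supported continuous function $\chi\colon A\to[0,1]$ equal to $1$ on $A_0$.

Every point of $\pi^{-1}(\Omega A)$ has a unique expression $\gamma\cdot(v,y)$ with $\gamma\in\Omega$, $v\in A$ and $y\in\mathbb R^d$. Here each piece of $A$ uses the trivialization, and the isotopy, of a member of $\mathcal U$ containing it. Put
$$h\big(\gamma\cdot(v,y)\big)=\gamma\cdot\big(v,\ g_{\chi(v)\psi(\gamma)}(y)\big),$$
and let $h$ be the identity elsewhere. The formula is the identity outside a compact subset of the open set $\pi^{-1}(\Omega A)$. Hence $h$ is a homeomorphism of $M$.

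*4th step. Verification.* Let $\kappa\in C$ and $z\in M$. If neither $z$ nor $\kappa z$ lies in $\pi^{-1}(L_\psi A)$, then $h\kappa z=\kappa hz$. Otherwise $z=\gamma\cdot(v,y)$ with $\gamma,\kappa\gamma\in\Omega$, and
$$\kappa hz=\kappa\gamma\cdot(v,g_s(y)),\qquad h\kappa z=\kappa\gamma\cdot(v,g_{s'}(y)),\qquad|s-s'|\le\theta .$$
The parameters $s,s'$ lie in equal or consecutive phases. Since $\eta$-closeness is invariant, the two points are at distance at most $2\varepsilon/3$. Thus $\delta_C(h)<\varepsilon$.

An orbit in $E[R]$ contains a point $(v,y)$ with $v\in A_0$ and $|y|\le R$. The map $h$ sends it to $(v,g_1(y))\in U$.

Finally, every orbit in $E$ contains a point over $\gamma v$ for some $v\in A_0$ and $\gamma\in\Omega\setminus L_\psi$. This point is fixed by $h$, and so are all points outside $E$. This proves (b).

For (a), use a single set $B'\ni x$, a disc $A\subseteq B'$ through $x$, and $\chi(x)=1$. ∎

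### 3.3. A criterion for minimality

We give the set of $\Gamma$-flows on $M$ the topology of uniform convergence on compact subsets of $\Gamma\times M$. It is closed in $C(\Gamma\times M,M)$, hence completely metrizable.

**Theorem 3.3.** *Let $\mathcal F\colon\Gamma\curvearrowright M$ have a linked atlas. Let $\mathcal A$ be the closure of the set of topological conjugates of $\mathcal F$. Then the free minimal flows form a dense $G_\delta$ subset of $\mathcal A$. If $\mathcal F$ has an invariant probability measure, then so does every flow in $\mathcal A$.*

**Remark 3.4.** The bases of the charts are not assumed minimal. The existence of two crossing charts takes the place of that assumption.

*Proof of Theorem 3.3.* Call an open set $U$ *full* if, for all $C$ and $\varepsilon$, there is $h$ with $\delta_C(h)<\varepsilon$ and $\Gamma h^{-1}(U)=M$. The first three steps show that every non-empty open set is full.

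*1st step. Suppose that for all $C,\varepsilon$ there are $h$ with $\delta_C(h)<\varepsilon$ and a full set $V$ with $\overline V\subseteq\Gamma h^{-1}(U)$. Then $U$ is full.*

Fix $C$ and $\varepsilon$, and take such $h$ and $V$. By compactness there are a finite set $C'\subseteq\Gamma$ and $\eta>0$ with the following property: for each $z\in\overline V$, the $\eta$-ball about $\gamma z$ lies in $h^{-1}(U)$ for some $\gamma\in C'$.

Choose $h'$ with $\Gamma h'^{-1}(V)=M$ and $\delta_{C\cup C'}(h')<\eta$. Every orbit contains a point $w$ with $h'w\in V$, and then $h'\gamma w\in h^{-1}(U)$ for some $\gamma\in C'$. So $\Gamma(hh')^{-1}(U)=M$. Since $h$ is uniformly continuous, $\delta_C(hh')<\varepsilon$ once $\delta_C(h')$ is small enough.

*2nd step. If $\pi(U\cap E)=B$ for some chart $E\to B$ of the atlas, then $U$ is full.*

List the charts as $\pi_t\colon E_t\to B_t$, $t=1,\dots,s$, so that $E_1=E$ and each later chart is adjacent to an earlier one. The maps $\pi_t$ are open and the bases are compact. So there is $R_0$ such that

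- the sets $E_t(R_0)$ cover $M$, and
- $\pi_t(E_t\cap E_{t'}(R_0))=B_t$ whenever $E_t$ and $E_{t'}$ are adjacent.

Put $O_t(R)=E_1(R)\cup\dots\cup E_t(R)$. We show by downward induction on $t$ that $O_t(R)$ is full for every $R>R_0$.

For $t=s$ this set is $M$. For $t<s$, apply Lemma 3.2(b) to $O_t(R)$ and the chart $E_{t+1}$. Since $O_t(R)$ is invariant and every orbit contains a fixed point of $h$,
$$\Gamma h^{-1}(O_t(R))\supseteq O_t(R)\cup E_{t+1}[R]\supseteq\overline{O_{t+1}(R')}\qquad(R_0<R'<R).$$
The first step completes the induction.

Lemma 3.2(b), applied to $U$, gives $\Gamma h^{-1}(U)\supseteq E_1[R]=\overline{O_1(R)}$. So $U$ is full, again by the first step.

*3rd step. Every non-empty open set $U$ is full.*

Let $E$ and $E'$ cross, and let $Z\subseteq E\cap E'$ be a compact set as in Definition 2.2. Suppose first that $U$ meets $E$, and pick $x\in\pi(U\cap E)$. By Lemma 3.2(a), there are $h$ with arbitrarily small $\delta_C(h)$ and $Z\cap E_x\subseteq h^{-1}(U)$. Choose an open set $V\supseteq Z\cap E_x$ with $\overline V\subseteq h^{-1}(U)$. Then $\pi'(V\cap E')=B'$, so $V$ is full by the second step. Hence $U$ is full.

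Next, suppose that every open set meeting a chart $E''$ is full, and that $U$ meets a chart $\tilde E$ adjacent to $E''$. Pick $x\in\tilde\pi(U\cap\tilde E)$. By adjacency there is a point $z\in\tilde E_x\cap E''$. Lemma 3.2(a) gives $h$ with small $\delta_C(h)$ and $z\in h^{-1}(U)$. All neighbourhoods of $z$ are full, so $U$ is full by the first step. The adjacency graph is connected, and the claim follows.

*4th step. The category argument.* For a non-empty open set $U$, let $\mathcal A_U$ be the set of flows in $\mathcal A$ all of whose orbits meet $U$. It is open, by compactness of $M$.

It is also dense. Given a conjugate $g\mathcal Fg^{-1}$, choose $h$ with $\Gamma h^{-1}(g^{-1}U)=M$ and $\delta_C(h)$ small. Then $(gh)\mathcal F(gh)^{-1}$ lies in $\mathcal A_U$ and is close to $g\mathcal Fg^{-1}$.

For a compact set $C\subseteq\Gamma\setminus\{1\}$, consider the flows in which no element of $C$ has a fixed point. They form an open set containing all conjugates of $\mathcal F$. Let $U$ run through a countable base, and let $C$ run through an exhaustion of $\Gamma\setminus\{1\}$. Baire's theorem gives the first assertion.

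If $\mathcal F_i\to\mathcal F_\infty$ and $\mu_i$ is $\mathcal F_i$-invariant, then every weak\* limit point of $(\mu_i)$ is $\mathcal F_\infty$-invariant. This gives the second assertion. ∎

## 4. Topological-Algebraic Aspects

Unless stated otherwise, in this chapter and the next $G=\mathrm{SL}_n(\mathbb R)$ with $n\ge2$, $K=\mathrm{SO}(n)$, and $H$ is the group of upper triangular matrices in $G$ with positive diagonal. We identify $G/H$ with $K$.

A closed $G$-manifold $Y$ is *$K$-framed* if, for some $m$, the space $Y\times\mathbb R^m$ is $K$-equivariantly homeomorphic to an open subset of an orthogonal representation of $K$. The same then holds for every larger $m$.

### 4.1. A homogeneous flow

The following flow will provide both the towers and the invariant measure.

**Lemma 4.1.** *There is a closed connected parallelizable manifold $P$ with a smooth free $G$-action that preserves a probability measure and is $K$-framed.*

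*Proof.* Put $L=\mathrm{SL}_{n+1}(\mathbb R)$, let $\Lambda\subseteq L$ be a lattice from (R5), and put $P=L/\Lambda$. Let $G$ act through the upper left block. The action preserves Haar measure. The action of $L$ gives an equivariant trivialization $TP\cong P\times\mathfrak l$, where $\mathfrak l$ is the adjoint representation.

If $g\in G$ fixes a point, then $g$ is conjugate to some $\lambda\in\Lambda$. This $\lambda$ has eigenvalue $1$, so $\lambda-1$ has reduced norm zero. In a division algebra this forces $\lambda=1$. So the action is free.

By (R4), $P$ embeds $K$-equivariantly in a representation $V$ of $K$. Every irreducible representation of $K$ occurs in a tensor power of $\mathbb R^{n+1}$. So we may assume that $V$ is the restriction of a representation of $L$.

Since $K$ acts freely on $P$, the $K$-vector bundles over $P$ are the same as the vector bundles over $K\backslash P$. The substitution $(g,v)\mapsto(g,g^{-1}v)$ identifies the bundle corresponding to $P\times V$ with the flat bundle $(K\backslash L)\times_\Lambda V$. Its rational Pontryagin classes vanish, so its reduced class in $KO(K\backslash P)$ has finite order $c$.

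Embed $P$ in $V^c\oplus\mathfrak l\oplus\mathbb R^p$. The normal bundle is stably isomorphic to $P\times V^c$, hence stably trivial over $K\backslash P$. It is therefore trivial for large $p$. An invariant tubular neighbourhood gives the $K$-framing. ∎

We put $Q=G/H\times P$. This is a closed connected manifold with a smooth free $G$-action.

### 4.2. Switching off a flow

Let $H$ be a closed subgroup of any Lie group $G$. A *contraction* of $H$ is a continuous family of homomorphisms $\iota_t\colon H\to G$, $t\in[0,1]$, with $\iota_0$ trivial and $\iota_1$ the inclusion.

The triangular group has a contraction with values in $H$. First multiply the entry $(i,j)$ by $s^{j-i}$ for $i<j$, with $s$ decreasing from $1$ to $0$. Then raise the diagonal entries to the power $s$, with $s$ again decreasing from $1$ to $0$.

Fix a contraction, and a continuous function $\sigma\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $Y$ be a closed $G$-manifold, and suppose that $Y\times\mathbb R^m$ is an open subset of a manifold $Z$. The formula
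$$h*(y,u)=\big(\iota_{\sigma(|u|)}(h)\,y,\ u\big),\tag{4.1}$$
extended by the identity, defines a continuous action of $H$ on $Z$. For this action $Y\times D^m$ is a tube.

**Lemma 4.2.** *The $G$-bundle $G\times_HZ\to G/H$ contains the tube $(G/H\times Y)\times D^m$.*

*Suppose moreover that $G=\mathrm{SL}_n(\mathbb R)$, and that $K$ acts on $Z$ extending its action on $Y\times\mathbb R^m$. Then $G\times_HZ$ can be identified with $K\times Z$ so that $K$ acts diagonally and the tube is the obvious subset $K\times Y\times D^m$.*

*Proof.* For $|u|\le1$, the map $[g,(y,u)]\mapsto(gH,gy,u)$ is well defined, bijective and equivariant. The second identification is $[k,z]\mapsto(k,kz)$ for $k\in K$. The two maps agree on the tube. ∎

### 4.3. A tube in a sphere

The whole group $G$ cannot be switched off in this way. Nevertheless, $Q$ can be placed in a $G$-sphere.

**Lemma 4.3.** *For all sufficiently large $a$ there is a $G$-manifold $S$ that contains a tube $Q\times D^a$ and is $K$-equivariantly homeomorphic to the unit sphere of an orthogonal representation of $K$.*

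*Proof. 1st step.* Let $G$ act on $\mathbb R^l\oplus\bigoplus_{i=1}^{n-1}\Lambda^i\mathbb R^n$ trivially on the first summand and by $v\mapsto|v|\,gv/|gv|$ on each of the others. This action is continuous and preserves the unit sphere $S_0$. It is linear on $K$, and smooth on the invariant open set where all the exterior components are non-zero.

Let $o\in S_0$ be the unit vector proportional to
$$(0,\ e_1,\ e_1\wedge e_2,\ \dots,\ e_1\wedge\dots\wedge e_{n-1}).$$
Its isotropy group is exactly $H$. Its orbit $\mathcal O\cong G/H$ is a compact submanifold with normal bundle $G\times_HN$, where $N=T_oS_0/T_o\mathcal O$.

Blow up $\mathcal O$, replacing it by its bundle of normal rays. We obtain a compact $G$-manifold $S_1$ with boundary $G\times_H\partial D$. Here $D$ is the unit disc of $N$, and $H$ acts on $\partial D$ through its action on rays.

*2nd step.* Extend the action of $H$ from $\partial D$ to $D$ by letting $h$ act on the sphere of radius $r$ as $\iota_{\max(0,2r-1)}(h)$ acts on rays. This action is trivial on the ball of radius $1/2$.

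For large $l$, embed $P\times\mathbb R^a$ as an open subset of that ball, where $a=\dim N-\dim P$. Change the action there by (4.1). Put
$$S=S_1\cup_{G\times_H\partial D}(G\times_HD).$$
By Lemma 4.2, $S$ contains the tube $Q\times D^a$.

As a $K$-space, $G\times_HD$ is $K\times D$. A $K$-invariant tubular neighbourhood of $\mathcal O$ identifies $S_1$ with $S_0$ minus $K\times\operatorname{int}D$, compatibly on the boundary. Hence $S$ is $K$-equivariantly homeomorphic to $S_0$. ∎

## 5. Algebraic-Topological Aspects

### 5.1. Complements of tubes

Let any group act on a sphere $S$ containing a tube $Y\times D^a$, with $a\ge3$. Let $X$ be the suspension of $S$, that is, $S\times\mathbb R$ together with two fixed poles $t=\pm\infty$. It contains the tube
$$Y\times D^{a+1}=\{(y,u,t):|u|^2+t^2\le1\}.$$
We identify $Y$ with the core of this tube. Let $W$ be $X$ with the open tube of radius $1/2$ removed. Then $\partial W=Y\times S^a$, and this boundary has an invariant product collar.

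**Lemma 5.1.**

- *(a) The manifold $W$ is $(a-1)$-connected.*
- *(b) The set $X\setminus Y$ is the union of two invariant open cones $O_+$ and $O_-$, which intersect. Whether a point $(y,u,t)$ of the tube lies in $O_\pm$ does not depend on $y$.*

*Proof.* The pair $(Y\times D^{a+1},Y\times S^a)$ is $a$-connected, hence so is $(X,W)$. The sphere $X$ is $a$-connected as well. This gives (a).

Let $\rho\colon S\to[0,1]$ be equal to $|u|$ on the tube and to $1$ elsewhere. This function is continuous and invariant. Put
$$O_\pm=\{(s,t):\pm t+\rho(s)>0\}\cup\{t=\pm\infty\}.$$
With the radial coordinate $(\pm t+\rho(s))^{-1}$, each of these is the open cone over the flow on $S$. A point lies in neither set exactly when $\rho(s)=t=0$, that is, when it lies in $Y$. Both sets contain the points with $t=0$ and $\rho(s)>0$. ∎

### 5.2. Joins

We now build a manifold whose homotopy type in low dimensions is that of the join of $Y$ and $Q$.

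**Proposition 5.2.** *Let $Y$ be a closed $c$-connected $G$-manifold, where $c\ge0$. Suppose that $Y$ is $K$-framed and is covered by finitely many conical charts. Then there is a closed $(c+2)$-connected $K$-framed $G$-manifold $Y^+$ that has a linked atlas and contains an equivariant copy of $Y$.*

*Proof. 1st step. The manifold and the flow.* Fix large integers $a,b\ge c+4$.

Apply Section 5.1 to the $G$-sphere of Lemma 4.3. We obtain $G$-spaces $X$, $W$ and $O_\pm$, with $\partial W=Q\times S^a$.

Next embed $Y\times\mathbb R^b$ as an open $K$-invariant subset of a representation $V$ of $K$. Let $H$ act on the sphere $V\cup\{\infty\}$ by (4.1). Section 5.1 gives $X'$, $W'$ and $O'_\pm$, with $\partial W'=Y\times S^b$. These spaces carry both the action of $H$ and the action of $K$ coming from $V$.

Pull the bundle $G\times_HX'$ back along $Q\to G/H$. By Lemma 4.2, we obtain a $G$-action on $X'\times Q$ that covers the action on $Q$. It preserves $W'\times Q$ and $O'_\pm\times Q$. It is diagonal on the tube $Y\times D^{b+1}\times Q$, and its restriction to $K$ is diagonal everywhere.

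Put
$$Y^+=\partial(W'\times W)=(Y\times S^b\times W)\ \cup\ (W'\times Q\times S^a).$$
Let $G$ act diagonally on the first piece, and by the action just described on the second. The two actions agree on the common boundary $Y\times S^b\times Q\times S^a$. A pole of $X$ is a fixed point in $W$, so $Y^+$ contains an equivariant copy of $Y$.

*2nd step. Connectivity.* By Lemma 5.1(a), $W$ and $W'$ are $(c+3)$-connected. The boundary $\partial W$ is connected, and $\partial W'$ is $c$-connected. So $(W,\partial W)$ is $1$-connected and $(W',\partial W')$ is $(c+1)$-connected.

The product of a $p$-connected pair and a $q$-connected pair is $(p+q+1)$-connected. Hence $(W'\times W,Y^+)$ is $(c+3)$-connected, and $Y^+$ is $(c+2)$-connected.

*3rd step. The framing.* The inclusion $Y^+\subseteq X'\times X$ is $K$-equivariant. Moving the radial coordinates of the two tubes simultaneously gives a $K$-invariant bicollar $Y^+\times\mathbb R\subseteq X'\times X$.

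Both $X$ and $X'$ are $K$-equivariantly homeomorphic to unit spheres of representations. So $X\times\mathbb R$ and $X'\times\mathbb R$ are open subsets of representations. It follows that $Y^+\times\mathbb R^3$ is one too.

*4th step. The atlas.* Enlarge each of the two pieces by an invariant open collar in the other. This gives an invariant open cover of $Y^+$ by two sets, equivariantly homeomorphic to
$$Y\times S^b\times(X\setminus Q)\qquad\text{and}\qquad(X'\setminus Y)\times Q\times S^a .$$
Cover $S^a$ by two copies $\Delta_\pm$ of $\mathbb R^a$, the complements of two antipodal points. Cover $S^b$ by $\Delta'_\pm$ in the same way. By Lemma 5.1(b), the following sets, with all choices of signs, are conical charts covering $Y^+$:

- type I: $E\times\Delta'_\pm\times O_\pm$, over the base $B$ of one of the given charts $E$ of $Y$;
- type II: $O'_\pm\times Q\times\Delta_\pm$, over the base $Q$.

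Any two charts of type I with the same $E$ are adjacent. Any two charts of type II are adjacent.

Fix $E$ and points $u'\in S^b$, $u\in S^a$. The compact set $E[0]\times\{u'\}\times Q\times\{u\}$ lies in the common boundary of the two pieces. By the last assertion of Lemma 5.1(b), it is contained in a single chart of type I built on $E$, and in a single chart of type II. It projects onto $B\times Q$, so these two charts cross. As this holds for every $E$, the adjacency graph is connected. ∎

## 6. Free Minimal Flows

### 6.1. Linear groups

We can now prove the main result.

**Theorem 6.1.** *For all $n\ge2$ and $j\ge1$ there is a closed $j$-connected smooth manifold $M$ with the following property. Let $\Gamma$ be a non-compact Lie group that embeds in $\mathrm{SL}_n(\mathbb R)$, and let $N$ be a closed connected smooth manifold. Then there is a free minimal flow $\Gamma\curvearrowright M\times N$ that preserves a smooth volume and is ergodic with respect to it.*

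**Remark.**

- Since $\mathrm{GL}_{n-1}(\mathbb R)$ embeds in $\mathrm{SL}_n(\mathbb R)$, the theorem covers every non-compact linear Lie group. Examples are all non-trivial simply connected solvable groups, $\mathrm{SL}_n(\mathbb R)$ itself, and all countably infinite linear groups, such as $\mathrm{SL}_n(\mathbb Z)$.
- Non-compactness is needed. If a compact group acts freely and minimally, the phase space is homeomorphic to the group.
- The homotopy groups of $M\times N$ in degrees up to $j$ are those of $N$. In particular, every finitely presented group occurs as the fundamental group.
- For $\Gamma=\mathrm{SL}_n(\mathbb R)$ and $N$ a point, we get a volume-preserving flow on a simply connected manifold. So the conclusion of Gromov's theorem in Section 1.3 fails for actions by homeomorphisms, even free and minimal ones.

*Proof of Theorem 6.1.* The manifold $P$ of Lemma 4.1 is connected and $K$-framed. It is itself a conical chart, with fibre $\mathbb R^0$. Apply Proposition 5.2 to it $j$ times. We obtain a closed $j$-connected $G$-manifold $M$ with a linked atlas and an equivariant copy of $P$. Some product $M\times\mathbb R^m$ is an open subset of a Euclidean space, so $M$ is smoothable by (R3).

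Let $G$ act trivially on $N$, and cover $N$ by finitely many coordinate balls. Since $N$ is connected, the products of the charts of $M$ with these balls form a linked atlas of $M\times N$. The copy of $P$ carries an invariant probability measure.

Restrict the action to $\Gamma$ and apply Theorem 3.3. We obtain a free minimal $\Gamma$-flow on $M\times N$ with an invariant probability measure, hence with an ergodic one, $\mu$.

The measure $\mu$ has full support, because the flow is minimal. It has no atoms, because all orbits are infinite. By (R2), some homeomorphism carries $\mu$ to a normalized smooth volume. Conjugating the flow by this homeomorphism finishes the proof. ∎

### 6.2. Simply connected and semisimple groups

Lemma 4.3 uses linearity. If we ask only for a simply connected phase space, Lemma 4.2 suffices.

**Theorem 6.2.** *Let $\Gamma$ be a non-compact Lie group that embeds in a connected semisimple Lie group, with arbitrary centre. Then there is a free minimal $\Gamma$-flow on a closed simply connected manifold. In particular, this holds for every non-compact simply connected Lie group and every non-compact connected semisimple Lie group.*

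**Remark.**

- A compact simply connected group acts freely and minimally on itself. Hence *every* simply connected Lie group has a free minimal flow on a closed simply connected manifold.
- Some connected Lie groups embed in no semisimple group, for instance the quotient of the Heisenberg group by an infinite cyclic central subgroup. Our results do not cover them.

*Proof of Theorem 6.2.* In this proof $G$ denotes a connected semisimple group in which $\Gamma$ embeds. Let $G=KAN$ be an Iwasawa decomposition. The centre $Z$ of $G$ is finitely generated and lies in $K$, and $K/Z$ is compact; see [Kn, Ch. VI].

*1st step. A cocompact subgroup with a contraction.* Let $Z_0\subseteq Z$ be a free abelian subgroup of finite index. Then $H=Z_0AN\cong Z_0\times AN$ is closed and cocompact in $G$.

Keep $Z_0$ fixed, and conjugate $AN$ by a one-parameter subgroup of $A$ that contracts $N$. In the limit we reach the projection of $AN$ onto $A$. Then scale $A$ down to the identity.

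It remains to contract $Z_0$. The group $K$ is the product of a vector group and a compact connected group. So its centre lies in a connected abelian subgroup. Choose logarithms, in that subgroup, of a basis of $Z_0$, and scale them to zero. Altogether we obtain a contraction of $H$.

*2nd step. A free base.* Apply Lemma 4.1 to $\mathrm{SL}(\mathfrak g)$, and let $G$ act on the resulting manifold $P$ through the adjoint representation. Let $H$ act on the circle $\mathbb T^1$ through the projection $H\to Z_0$ and an injective homomorphism $Z_0\to\mathbb T^1$. Put
$$Q=P\times(G\times_H\mathbb T^1).$$
An element of $G$ with a fixed point in $P$ is central. A central element with a fixed point in the second factor lies in $Z\cap H=Z_0$ and acts trivially on $\mathbb T^1$, so it is trivial. Thus $G$ acts freely and smoothly on $Q$.

The second factor is diffeomorphic to the compact connected Lie group $(K\times\mathbb T^1)/Z_0$. Hence $Q$ is closed, connected and parallelizable. It maps equivariantly to $G/H$.

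*3rd step. The manifold.* For large $a$, embed $Q\times\mathbb R^a$ as an open subset of a sphere, and let $H$ act on that sphere by (4.1). Take $X$, $W$ and $O_\pm$ from Section 5.1. Let $\mathcal W\to Q$ be the pull-back of $G\times_HW$. By Lemma 4.2, its boundary is $Q\times Q\times S^a$, with the diagonal action and an invariant product collar.

Let $M$ be the union of two copies of $\mathcal W$, glued by $(q,q',u)\mapsto(q',q,u)$. The fibre $W$ is simply connected. So the inclusions of the boundary in the two copies induce the two projections $\pi_1(Q)\times\pi_1(Q)\to\pi_1(Q)$. By van Kampen's theorem, $M$ is simply connected.

Each copy of $\mathcal W$, enlarged by a collar in the other, is the pull-back of $G\times_H(X\setminus Q)$. It is therefore the union of two adjacent conical charts, with fibres $O_+$ and $O_-$. A set $Q\times Q\times\{u\}$ lies in one chart of each pair, so those two charts cross. The four charts form a linked atlas, and Theorem 3.3 gives the required flow.

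*4th step. Simply connected groups.* Let $\Gamma=R\rtimes S$ be the Levi decomposition of a simply connected Lie group. Let $S'$ be the image of $S$ in the automorphism group of the Lie algebra of $R$. By (R6), $R\rtimes S'$ is linear. The natural map $\Gamma\to(R\rtimes S')\times S$ is injective. Hence $\Gamma$ embeds in a connected semisimple group $\mathrm{SL}_n(\mathbb R)\times S$. ∎
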